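# The detection threshold of the assortative block model with many communities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the sparse stochastic block model with $q$ communities and edge probabilities $a/n$ inside and $b/n$ between communities. For $1<a/b\le R$ and every $q\ge q_0(R)$, we find the exact average degree at which the communities become detectable. We also find the limiting conditional entropy of the labels at every degree. Both are as predicted by Decelle, Krzakala, Moore and Zdeborová.

## 1. Introduction

The stochastic block model is the basic example of a random graph with hidden structure. Each vertex $v\in[n]$ receives an independent uniform label $\sigma_v\in[q]$. Pairs of vertices are then joined independently, with probability $a/n$ if their labels agree and $b/n$ otherwise. The resulting graph $G$ has average degree $d=(a+(q-1)b)/q$. We study the *assortative* case $a>b>0$, holding $r=a/b$ fixed while $d$ varies.

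*Detection* is possible if some test distinguishes $G$ from $G(n,d/n)$ with error probability tending to $0$. The *agreement* of an estimator of $\sigma$ is the fraction of vertices it labels correctly, maximized over permutations of $[q]$. *Recovery* is possible if, with probability tending to $1$, some estimator has agreement exceeding $1/q$ by a positive constant.

In 2011 Decelle, Krzakala, Moore and Zdeborová [10] predicted the threshold for both tasks. For large $q$ their prediction reads as follows. Place a uniform label $\xi$ at the root of a Galton–Watson tree with Poisson$(d)$ offspring. Give a child of a vertex labeled $i$ the label $j$ with probability
$$P(i,j)=\frac{1+(r-1)\mathbf 1\{i=j\}}{q+r-1}.$$
Let $W$ be the intersection over $\ell$ of the $\sigma$-fields generated by the tree and the labels at depth at least $\ell$. The law of $\xi$ given $W$ is what belief propagation computes when started from the true labels. Now let $(\xi,\xi')$ have law $P(i,j)/q$, and grow separate trees from the two labels. The *Bethe entropy* is
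$$\mathcal B(d)=H(\xi\mid W)-\frac d2\,I(\xi;\xi'\mid W,W').$$
Without the conditioning this expression is $\log q-dK/2$, where
$$K=I(\xi;\xi')=\frac{r\log r}{q+r-1}-\log\Big(1+\frac{r-1}{q}\Big).$$
The predicted threshold is the degree at which $\mathcal B(d)$ overtakes $\log q-dK/2$.

Put $d_1=2\log q/K$ and $\lambda=(r-1)/(q+r-1)$. Banks, Moore, Neeman and Netrapalli [4] confined the threshold to the interval
$$\Big[\frac{2\log(q-1)}{(q-1)\lambda^2},\ d_1\Big].$$
As $q\to\infty$, the ratio of its endpoints tends to $(r-1)^2/(r\log r-r+1)>2$. To our knowledge, the threshold has not been located even to first order in $q$. We locate it exactly.

**Theorem 1.** *For every $R>1$ there are $q_0$ and $\gamma_0>0$ such that the following holds for $q\ge q_0$ and $1<r\le R$. Let*
$$d_c=\inf\{d\ge\tfrac45d_1:\ \mathcal B(d)>\log q-dK/2\}.$$
*Then $(1-q^{-\gamma_0})d_1\le d_c\le d_1$, and:*

*(i) If $d<d_c$, the law of $G$ is contiguous with respect to $G(n,d/n)$, so detection is impossible. The agreement of every estimator tends to $1/q$ in probability.*

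*(ii) If $d>d_c$, detection and recovery are possible.*

We also determine how much $G$ reveals about $\sigma$.

**Theorem 2.** *For the same $q$ and $r$,*
$$\lim_{n\to\infty}\frac{H(\sigma\mid G)}{n}=\begin{cases}\log q-dK/2,& d\le\frac45d_1,\\ \max\{\log q-dK/2,\ \mathcal B(d)\},& d\ge\frac45d_1.\end{cases}$$

Our estimators are not efficient, and we do not treat small $q$ or unbounded $a/b$.

For two communities the threshold is $d\lambda^2=1$, by work of Mossel, Neeman and Sly [17], [19] and Massoulié [15]. Mossel, Sly and Sohn [20] extended this to $q=3,4$ at large degree. Abbe and Sandon [2] showed that $d\lambda^2>1$ suffices for all $q$, and that it is not necessary when $q$ is large. When the number of communities grows with $n$, Chin, Mossel, Sohn and Wein [6] found the recovery threshold up to a constant factor.

For $a<b$ the prediction is a theorem of Coja-Oghlan, Krzakala, Perkins and Zdeborová [8]. It was preceded by the result of Bapst et al. [5] on planted colorings with many colors. The interpolation in [8] needs a convexity property that fails for $a>b$; see Dominguez and Mourrat [11]. In the assortative case, the entropy was found for $q=2$ by Yu and Polyanskiy [22], following [1]. Gu and Polyanskiy [12] found it for general $q$ when $d\lambda^2$ is sufficiently far above $1$. The limit $d\to\infty$ is treated in [14]. At our threshold $d$ is finite and $d\lambda^2=O(\log q/q)$.

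In place of interpolation we use the method of Achlioptas and Naor [3]. They write a second moment as a competition between entropy and energy over doubly stochastic matrices, and then discard the column constraints so that the rows can be optimized separately. The lower bound in [4] applies their inequality directly.

We first lower the energy by conditioning on the absence of dense subsets inside the communities, an instance of the noise conditioning of [21]. The relaxed inequality then holds slightly *beyond* the threshold, for all matrices with no entry close to $1$. Hence, once $G$ differs substantially from $G(n,d/n)$, a sample from the posterior nearly reproduces at least one community. Symmetry and concentration turn this into recovery of all communities from arbitrarily little side information. A contraction estimate on the tree then identifies the entropy.

The last step follows the scheme of [18], [1] and [12], but the contraction must now hold far below $d\lambda^2=1$. The integral formula for $\mathcal B$ that we use is a form of the Maxwell construction [16]. The passage from trivial overlap to contiguity is in the spirit of [7], and setting aside the overlaps near permutation matrices goes back to [9].

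## 2. Preliminaries

Fix $R$ and put
$$\varepsilon=\frac1{50R},\qquad \eta=\frac\varepsilon4,\qquad \gamma=\frac{\varepsilon^2}{R}.$$
We always assume that $q$ is large in terms of $R$. The symbols $o(\cdot)$ and $O(\cdot)$ refer to $n\to\infty$ with $q,a,b$ fixed, while the constant in $O_R(\cdot)$ depends only on $R$. "W.h.p." means with probability $1-o(1)$. Write
$$\kappa=r-1,\quad \beta=\frac bq,\quad N=\frac nq,\quad D=\frac{dK}{2}=\frac d{d_1}\log q,\quad \Lambda=\frac\beta2(r\log r-\kappa),$$
and $d_2=(1+\eta/4)d_1$. Note that $d=\beta(q+\kappa)$. From
$$r\log r-\kappa=\kappa^2\int_0^1\frac{1-s}{1+s\kappa}\,ds\tag{1}$$
and $\kappa\le(q+\kappa)\log(1+\kappa/q)\le\kappa+\kappa^2/(2q)$ we obtain
$$4\Lambda\le\beta\kappa^2\le4R\Lambda,\qquad (1-R/q)\Lambda\le D\le\Lambda.\tag{2}$$

Let $\mathbb P$ denote the block model and $\mathbb Q$ the law of $G(n,d/n)$. For $\tau\in[q]^n$ let $L_\tau(G)=\mathbb P(G\mid\sigma=\tau)/\mathbb Q(G)$, and put $L=q^{-n}\sum_\tau L_\tau$. A *posterior sample* is a labeling $\tau$ drawn with probability proportional to $L_\tau(G)$. Then $(G,\tau)$ has the same law as $(G,\sigma)$. Averages over a posterior sample are written $\langle\cdot\rangle$.

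Let $F_n=\frac1n\mathbb E\log L\ge0$ be the normalized relative entropy between the two graph laws. Since $\mathbb E\log L_\sigma=nD+O(1)$,
$$F_n=\tfrac1nH(\sigma\mid G)-(\log q-D)+o(1).\tag{3}$$
Deleting edges independently, which we call *thinning*, lowers $d$ in both models and preserves $r$. So $F_n$ is nondecreasing in $d$.

Write $V_i=\sigma^{-1}(i)$. A labeling is *balanced* if all its classes have size $N\pm n^{2/3}$. Both $\sigma$ and a posterior sample are balanced w.h.p. The *overlap* $A=A(\sigma,\tau)$ has entries $A_{ij}=|V_i\cap\tau^{-1}(j)|/N$. For balanced labelings it is doubly stochastic up to $o(1)$.

Let $J$ be the matrix with all entries $1/q$, and let $\bar A=(I-J)A(I-J)$. In the Frobenius norm, $\|\bar A\|\le\|A-J\|$. Put $\chi(i,j)=q\mathbf 1\{i=j\}-1$. The edge probabilities are $\frac dn(1+\lambda\chi(\sigma_u,\sigma_v))$, and
$$\sum_{u,v}\chi(\sigma_u,\sigma_v)\chi(\tau_u,\tau_v)=n^2\|\bar A\|^2.\tag{4}$$
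Consequently, for any fixed $\sigma$ and $\tau$,
$$\mathbb E_{\mathbb Q}[L_\sigma L_\tau]=\prod_{u<v}\Big(1+\frac{d\lambda^2\chi(\sigma_u,\sigma_v)\chi(\tau_u,\tau_v)}{n-d}\Big)\le e^{\frac12d\lambda^2n\|A-J\|^2+O(1)}.\tag{5}$$

**Lemma 3.** *Suppose that changing one coordinate of $\sigma$ changes $f(\sigma,\tau)$ by at most $1$. Then $\log\sum_\tau L_\tau e^{f(\sigma,\tau)}$ has variance $O(n)$ under $\mathbb P$.*

*Proof.* Generate $G$ from $\sigma$ and one independent uniform variable per pair. Adding or deleting an edge changes every $\log L_\tau$ by $O(1)$. Resampling the variable of a pair alters $G$ with probability $O(1/n)$. Resampling a label alters a number of edges with bounded second moment. The Efron–Stein inequality gives the claim. ∎

In particular $\log L=nF_n+o(n)$ w.h.p. A *$t$-sample* reveals the label of each vertex independently with probability $t$. The theorems rest on three propositions.

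**Proposition 4.** *If $d\le\frac45d_1$ then $F_n\to0$. Suppose $d\le d_2$ and $F_n$ is bounded away from $0$ along a sequence of $n$. Then along that sequence, w.h.p., the overlap of $\sigma$ with a posterior sample has an entry larger than $1-\eta$.*

**Proposition 5.** *Let $d>0$ and $t\in(0,1)$, and suppose $F_n$ is bounded away from $0$ along a sequence of $n$. There is a randomized algorithm which, given $G$ and a $t$-sample, outputs sets $S_1,\dots,S_q$ such that, w.h.p. along that sequence, $|S_i\triangle V_i|\le\varepsilon N$ for all $i$.*

**Proposition 6.** *Let $d\ge\frac45d_1$. Then $0\le\mathcal B(d)\le q^{-\gamma/2}$ and $\liminf H(\sigma\mid G)/n\ge\mathcal B(d)$. Along any sequence on which the conclusion of Proposition 5 holds for every $t$, we have $H(\sigma\mid G)/n\to\mathcal B(d)$.*

*Proof of Theorems 1 and 2.* For $d\le\frac45d_1$, Theorem 2 follows from (3) and Proposition 4. For larger $d$, every limit point of $H(\sigma\mid G)/n$ is at least $\max\{\log q-D,\mathcal B(d)\}$, by (3) and Proposition 6. A limit point exceeding $\log q-D$ comes from a sequence on which $F_n$ is bounded away from $0$. By Propositions 5 and 6 it equals $\mathcal B(d)$. This proves Theorem 2.

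Thus $F(d)=\lim F_n$ exists, is nondecreasing, and satisfies $d_c=\inf\{d:F(d)>0\}$. The bounds on $d_c$ follow from $0\le\mathcal B\le q^{-\gamma/2}$, with $\gamma_0=\gamma/2$.

Suppose $d>d_c$. The event $L>e^{nF(d)/2}$ holds w.h.p. under $\mathbb P$. By Markov's inequality it has probability $o(1)$ under $\mathbb Q$, so detection is possible.

For recovery, thin to degree $\min\{d,d_2\}$ and draw a posterior sample. By Proposition 4, w.h.p. some $A_{ij}>1-\eta$. Choose a uniform permutation $\pi$ with $\pi(i)=j$. The mean of $\sum_lA_{l\pi(l)}$ is at least $1-\eta+\frac{q-2}{q-1}-o(1)>\frac32$. So the agreement is at least $3/(2q)$.

Now suppose $d<d'<d_c$. We claim that $\bar A(\sigma,\hat\sigma)\to0$ in probability for every randomized estimator $\hat\sigma(G)$. Obtain $G$ by thinning a graph $G'$ of degree $d'$, and put
$$Z=\sum_{uv\notin G}\Big(\mathbf 1\{uv\in G'\}-\frac{d'-d}{n-d}\Big)\chi(\hat\sigma_u,\hat\sigma_v).$$
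In the null model the terms are independent and centered given $(G,\hat\sigma)$. Bernstein's inequality shows that $Z\ge xn$ has exponentially small probability for each fixed $x>0$. In the block model, (4) and Chebyshev's inequality give
$$Z=\tfrac12(d'-d)\lambda n\|\bar A\|^2+o(n)\quad\text{w.h.p.}$$
If the claim failed, then along a subsequence some event would have probability bounded away from $0$ in the block model and exponentially small in the null model. By data processing this forces $F(d')>0$, a contradiction.

For balanced $\sigma$ we have $\bar A=A-JA+o(1)$. Hence $\sum_lA_{l\pi(l)}=1+\sum_l\bar A_{l\pi(l)}+o(1)$ for every $\pi$, and the agreement tends to $1/q$.

It remains to prove contiguity. Applied to a posterior sample, the claim gives $A\to J$ in probability. So w.h.p. $L\le2L^0$, where $L^0$ is the part of $L$ coming from $\tau$ with $\|A-J\|\le1/q$.

For independent uniform $\sigma$ and $\tau$, the matrix $A-J$ is an average of $n$ independent centered matrices. Each has norm at most $q$ and variance at most $1$ in every unit direction. Bernstein's inequality and a $\frac12$-net of the sphere give
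$$\Pr[\|A-J\|\ge y]\le5^{q^2}e^{-ny^2/10}\qquad(0\le y\le1/q).$$
By (2), $d\lambda^2\le\beta\kappa^2/q\le1/10$. So (5) yields $\mathbb EL^0=O(1)$, and $L$ is tight under $\mathbb P$. Finally, $\mathbb P(E)\le\mathbb P(L>M)+M\,\mathbb Q(E)$ for every graph property $E$ and every $M$. ∎

## 3. The second moment method and stochastic matrices

We now prove Proposition 4. Put $c=a/q=\beta r$ and $\zeta=2(\sqrt c+1)$. Let $\Omega$ be the event that $\sigma$ is balanced and that every set $S$ contained in a community spans at most $a|S|^2/(2n)+\zeta N$ edges. For balanced $\sigma$, Bernstein's inequality bounds the failure probability for one $S$ by $e^{-3N}$. There are $2^{N+o(n)}$ such sets, so $\Omega$ holds w.h.p.

For $0<y\le2$, let $L^{\le y}$ be the part of $L$ coming from balanced $\tau$ whose overlap with $\sigma$ has all entries at most $y$. We estimate $\mathbb E[L^{\le y}\mathbf 1_\Omega]$ one overlap at a time.

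Given a balanced $\sigma$, the fraction of all $\tau$ with overlap $A$ is at most
$$\exp\Big(-N\sum_{i,j}\varphi(A_{ij})+o(n)\Big),\qquad\text{where }\ \varphi(x)=x\log(qx)-x+\frac1q.\tag{6}$$
This is the usual entropy bound for the multinomial distribution in each row. The linear terms of $\varphi$ sum to zero over the matrix.

For fixed balanced $\sigma$ and $\tau$,
$$\mathbb E[L_\tau\mathbf 1_\Omega\mid\sigma]=\mathbb E_{\mathbb Q}[L_\sigma L_\tau]\cdot\widetilde{\mathbb P}(\Omega),$$
where $\widetilde{\mathbb P}$ is the product measure proportional to $L_\sigma L_\tau\mathbb Q$. Put $\rho=a/d\in(1,r]$. Under $\widetilde{\mathbb P}$, a pair inside a cell $V_i\cap\tau^{-1}(j)$ is an edge with probability $(1+o(1))\rho a/n$.

Consider a cell of size $xN$, and let $e_0=cx^2N/2$. Its edge count $\mathsf e$ is binomial with mean $\rho e_0+o(n)$, whereas $\Omega$ requires $\mathsf e\le e_0+\zeta N$. Markov's inequality applied to $\rho^{-\mathsf e}$ gives
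$$\widetilde{\mathbb P}(\mathsf e\le e_0+\zeta N)\le\exp\big(-e_0(\rho-1-\log\rho)+\zeta N\log\rho+o(n)\big).\tag{7}$$
Different cells are independent. We use (7) for the cells with $x\ge x_0:=1/(8R)$.

Define the energy of an entry by
$$\mathcal E(x)=\frac{\beta\kappa^2}{2}\Big(x-\frac1q\Big)^2-\mathbf 1\{x\ge x_0\}\Big[\frac{cx^2}{2}(\rho-1-\log\rho)-\zeta\log\rho\Big],$$
and let $g(A)=\sum_{i,j}\big(\mathcal E(A_{ij})-\varphi(A_{ij})\big)$. There are polynomially many overlaps, and $qd\lambda^2\le\beta\kappa^2$. So (5), (6) and (7) give
$$\mathbb E[L^{\le y}\mathbf 1_\Omega]\le\exp\Big(N\max_Ag(A)+o(n)\Big),\tag{8}$$
with the maximum taken over overlaps whose entries are at most $y$.

As in [3], we enlarge the domain to a product. With the row constraints absorbed into $\varphi$, we can even optimize one entry at a time.

**Theorem 7.** *Suppose $\Lambda\le2\log q$, $y\le2$ and $y\Lambda\le(1-\eta/2)\log q$. Then $g(A)\le0$ for every matrix $A$ with entries in $[0,y]$.*

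*Proof.* We show that $\mathcal E(x)\le\varphi(x)$ on $[0,y]$. By (2), $\beta\kappa^2\le8R\log q$.

First let $x<x_0$. Since $\varphi(1/q)=\varphi'(1/q)=0$ and $\varphi''(x)=1/x$ is decreasing, the ratio $\varphi(x)/(x-1/q)^2$ is decreasing in $x$. At $x_0$ it is at least
$$\frac{\log(qx_0)-1}{x_0}\ge4R\log q\ge\frac{\beta\kappa^2}2,$$
as required.

Now let $x_0\le x\le y$. We have $r-\rho\le r\kappa/q$, and $z-1-\log z$ has derivative at most $\kappa/r$ on $[1,r]$. Therefore
$$\frac c2(\rho-1-\log\rho)\ge\frac{\beta r}{2}\Big(\kappa-\log r-\frac{\kappa^2}{q}\Big)=\frac{\beta\kappa^2}{2}-\Lambda-O_R\Big(\frac{\log q}{q}\Big).$$
Also $\zeta\log\rho\le2(\sqrt{\beta r}+1)\kappa=O_R(\sqrt{\log q})$. It follows that
$$\mathcal E(x)\le\Lambda x^2+O_R(\sqrt{\log q})\le(1-\eta/2)\,x\log q+O_R(\sqrt{\log q}).$$
On the other hand $\varphi(x)\ge x\log q-1$. This is larger, because $x\ge x_0$ and $q$ is large. ∎

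*Proof of Proposition 4.* Under the hypotheses of Theorem 7, (8) and Markov's inequality give $L^{\le y}\le e^{o(n)}$ w.h.p. If $F_n$ is bounded away from $0$, Lemma 3 then gives $L^{\le y}/L\to0$ in probability. Thus, w.h.p., a posterior sample is balanced and its overlap has an entry larger than $y$.

For $d\le\frac45d_1$, (2) allows $y=1.1$. Balanced labelings have no such entry, so $F_n\to0$. For $d\le d_2$ we have $\Lambda\le(1+\eta/2)\log q$, which allows $y=1-\eta$. ∎

## 4. From one community to all of them

Theorem 7 does not exclude overlaps in which some rows have a large entry and the others are flat. We bypass these by symmetry.

*Proof of Proposition 5.* By (3), $F_n$ is bounded away from $0$ at $d=d_2$. After thinning we may therefore assume $d\le d_2$. Put
$$\Delta_i(\tau)=\min_j|V_i\triangle\tau^{-1}(j)|,\qquad\theta=\frac{t^2\eta^2}{8q^2}.$$

By Proposition 4, w.h.p. a posterior sample has $\Delta_i\le2\eta N+2n^{2/3}$ for some $i$. By symmetry, this holds for any given $i$ with probability at least $(1-o(1))/q$. So with probability at least $(1-o(1))/(2q)$ its posterior probability is at least $1/(2q)$. In that case
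$$\log\langle e^{-\theta\Delta_i}\rangle\ge-2\theta\eta N-o(n).$$
The left side has variance $O(n)$ by Lemma 3. Hence it is at least $-\frac52\theta\eta N$ w.h.p., and so w.h.p.
$$\big\langle\mathbf 1\{\Delta_i\le3\eta N\}\big\rangle\ge e^{-\frac52\theta\eta N}-e^{-3\theta\eta N}\ge e^{-\theta n}\qquad\text{for all }i.$$

The algorithm draws $\lceil e^{2\theta n}\rceil$ independent posterior samples, using only $G$, and lists all their classes. W.h.p. every $V_i$ is within distance $3\eta N$ of a listed set. For each $i$, the algorithm outputs a listed set $S$ that minimizes the number of revealed vertices in $S\triangle V_i$.

By Hoeffding's inequality, this number differs from $t|S\triangle V_i|$ by more than $t\eta N/2$ with probability at most $2e^{-4\theta n}$. A union bound over $i$ and the list shows that w.h.p. every output is within $4\eta N=\varepsilon N$ of its community. ∎

## 5. Contraction on the tree

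Throughout this section and the next, $d\ge\frac45d_1$, so that $\Lambda\ge\frac34\log q$.

An *observation* $X$ is a random variable, or a $\sigma$-field, defined jointly with a uniform label $\xi$. Let $\nu$ be the posterior vector of $\xi$ given $X$, and put
$$m(X)=\mathbb E\|\nu\|^2,\qquad\operatorname{err}(X)=q\max_i\mathbb E\min\{\nu_i,1-\nu_i\}.$$
Thus $\operatorname{err}(X)/q$ is the largest Bayes error among the $q$ questions "is $\xi=i$?". Call $X$ *accurate* if $\operatorname{err}(X)\le\varepsilon$.

We write $X\preceq X'$ if $X'$ determines $X$. In that case the posteriors form a martingale, so $m(X')-m(X)=\mathbb E\|\nu'-\nu\|^2$ and $\operatorname{err}(X')\le\operatorname{err}(X)$.

Let $\Gamma X$ be the observation of the root of the tree obtained by applying $X$ independently to each child. No symmetry of $X$ is assumed below.

**Lemma 8.** *If $X$ is accurate, then $\operatorname{err}(\Gamma X)\le2e^{-\gamma\Lambda}\le\varepsilon$. Moreover, whenever $X\preceq X'$,*
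$$m(\Gamma X')-m(\Gamma X)\le\tfrac12\big(m(X')-m(X)\big).$$

*Proof.* Fix $i$, and flag a child if its own posterior gives label $i$ probability above $\frac12$. Let $f_j$ be the probability that a child labeled $j$ is flagged, and let $f=\sum_jf_j$. Accuracy gives $(1-f_i)+\sum_{j\ne i}f_j\le\varepsilon$.

If the root has label $j$, the number of flagged children is Poisson with mean $\beta(f+\kappa f_j)$. Declare that $\xi=i$ when this number is at least $\beta(f+\kappa(1-2\varepsilon))$.

If $\xi=i$, the mean is at least $\beta(f+\kappa(1-\varepsilon))$, a quantity at most $2R\beta$. By the Poisson lower tail bound and (2), the test errs with probability at most
$$\exp\big(-\beta\kappa^2\varepsilon^2/(4R)\big)\le e^{-\gamma\Lambda}.$$

If $\xi\ne i$, the mean is at most $\beta z$, where $z=f+\kappa\varepsilon\le1.02$. The cutoff is $\beta(z+w)$ with $w=\kappa(1-3\varepsilon)$. By (1), the exponent in the Poisson upper tail bound is
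$$\beta w^2\int_0^1\frac{1-s}{z+sw}\,ds\ge\frac{0.94^2}{1.02}\cdot2\Lambda\ge\frac53\Lambda.$$
Hence $\operatorname{err}(\Gamma X)\le e^{-\gamma\Lambda}+qe^{-5\Lambda/3}\le2e^{-\gamma\Lambda}$.

For the second claim, condition on the number $k$ of children, which is independent of $\xi$. Upgrade the children from $X$ to $X'$ one at a time. The root posteriors form a martingale, so it suffices to sum the mean squares of its increments.

Consider one step. Let $\mu$ be the root posterior given the other $k-1$ children. Let $\nu$ and $\nu'=\nu+u$ be the two posteriors of the upgraded child's own label, computed from a uniform prior. The root posterior moves from $T(\nu)$ to $T(\nu')$, where $T(\nu)_i\propto\mu_i(1+\kappa\nu_i)$.

Along the path $p=T(\nu+su)$ we have $dp/ds=Cv$, where $C=\operatorname{diag}(p)-pp^{\mathsf T}$ and $|v_i|\le\kappa|u_i|$. The eigenvalues of $C$ lie in $[0,1]$, so
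$$\|Cv\|^2\le v^{\mathsf T}Cv=\sum_{i<j}p_ip_j(v_i-v_j)^2\le2\sum_ip_i(1-p_i)v_i^2.$$
Since $p_i\le r\mu_i$ and $1-p_i\le r(1-\mu_i)$, we get
$$\|T(\nu')-T(\nu)\|^2\le2r^2\kappa^2\sum_i\mu_i(1-\mu_i)u_i^2.$$

The joint law of the data from this child and from the others has density $q(1+\kappa\,\mu\cdot\nu')/(q+\kappa)\le r$ relative to the product of the marginals. Moreover $\mathbb E\mu_i(1-\mu_i)$ is at most its value $\omega_i(k-1)$ when none of the other children has been upgraded. So the step contributes at most $2r^3\kappa^2\sum_i\omega_i(k-1)\,\mathbb Eu_i^2$.

For Poisson $k$ we have $\mathbb E[k\,\omega_i(k-1)]=d\,\mathbb E\,\omega_i(k)\le d\operatorname{err}(\Gamma X)/q$. The contraction factor is therefore at most
$$2r^3\kappa^2\cdot\frac dq\cdot2e^{-\gamma\Lambda}\le32R^4\Lambda e^{-\gamma\Lambda}\le\frac12.\qquad∎$$

## 6. Proof of Proposition 6

Let $\delta$ be the observation that shows the label itself. Let $X^t$ show $X$ and, independently with probability $t$, also the label. Then $m(X^t)=t+(1-t)m(X)$. Define
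$$X_{t,1}=\Gamma X,\qquad X_{t,\ell+1}=\Gamma\big((X_{t,\ell})^t\big).$$
Thus $X_{t,\ell}$ shows the tree to depth $\ell$, a $t$-sample at depths $1,\dots,\ell-1$, and $X$ at depth $\ell$. By Lemma 8,
$$m(\delta_{t,\ell})-m(X_{t,\ell})\le2^{-\ell}\qquad\text{for every accurate }X.\tag{9}$$

Define $W_t$ like $W$, but with a $t$-sample of the non-root vertices included in each $\sigma$-field. Put $h(t)=H(\xi\mid W_t)$. By reverse martingale convergence, the posteriors of $\delta_{t,\ell}$ converge to that of $W_t$. Passing to the limit in $\ell$, we see that $\Gamma((W_t)^t)$ has the same posterior as $W_t$, and that $\operatorname{err}(W_t)\le2e^{-\gamma\Lambda}$.

Let $h_n(t)$ be the entropy of $\sigma_1$ given $G$ and a $t$-sample of the other vertices. The chain rule, applied in a uniformly random order, gives
$$\tfrac1nH(\sigma\mid G)=\int_0^1h_n(t)\,dt.\tag{10}$$

**Lemma 9.** *Fix $t\in(0,1)$ and $\ell\ge1$. Then $\liminf h_n(t)\ge H(\xi\mid\delta_{t,\ell})$. Along a sequence on which the conclusion of Proposition 5 holds for $t/2$,*
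$$\limsup h_n(t)\le\sup_{X\text{ accurate}}H(\xi\mid X_{t,\ell}).$$

We postpone the proof to Section 7.

**Lemma 10.** $\mathcal B(d)=\int_0^1h(t)\,dt$.

Proposition 6 follows from these two lemmas. By (9) and the uniform continuity of entropy on the simplex, both bounds in Lemma 9 tend to $h(t)$ as $\ell\to\infty$. Now use (10), Lemma 10 and Fatou's lemma. Furthermore $0\le\mathcal B(d)\le h(0)$. The best guess of $\xi$ from $W_0$ errs with probability at most $\operatorname{err}(W_0)\le2q^{-3\gamma/4}$, so Fano's inequality gives $h(0)\le q^{-\gamma/2}$.

*Proof of Lemma 10.* Take two labels with law $P(i,j)/q$, and apply observations $X$ and $Z$ independently to them. Let $\mathcal I(X,Z)$ be the mutual information of the results; it is symmetric in $X$ and $Z$. For $X\preceq X'$ put
$$\mathcal J(X,X')=\mathcal I(X',X')-2\mathcal I(X,X')+\mathcal I(X,X).$$
By the chain rule, this is the mutual information of the two copies of $X'$ given the two copies of $X$.

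We first show that
$$\mathcal J(X,X')\le C\big(m(X')-m(X)\big)^2\tag{11}$$
for a constant $C=C(q,r)$. Relative to independent labels, the two observations have joint density $w(\nu_1,\nu_2)=q(1+\kappa\,\nu_1\cdot\nu_2)/(q+\kappa)$. This function is affine in each argument and bounded away from $0$ and $\infty$. Given the copies of $X$, the joint law of the copies of $X'$ therefore has density
$$\frac{w(\nu_1',\nu_2')\,w(\nu_1,\nu_2)}{w(\nu_1',\nu_2)\,w(\nu_1,\nu_2')}=1+O\big(\|\nu_1'-\nu_1\|\,\|\nu_2'-\nu_2\|\big)$$
relative to the product of its marginals. Bounding relative entropy by the $\chi^2$-divergence gives (11).

Let $M_t=(W_t)^t$, which is accurate, and put
$$B(t)=(1-t)h(t)-\tfrac d2\,\mathcal J(M_t,\delta).$$
Then $B(0)=\mathcal B(d)$ and $B(1)=0$. Fix $t<t'$, and couple the samples so that $M=M_t\preceq M'=M_{t'}$. Lemma 8 gives
$$m(M')-m(M)\le(t'-t)+m(W_{t'})-m(W_t)\le(t'-t)+\tfrac12\big(m(M')-m(M)\big).$$
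By (11), $\mathcal J(M,M')\le4C(t'-t)^2$.

Define $\psi(Z)=\mathcal I(Z,M')-\mathcal I(Z,M)$. This is the information between $Z$ and $M'$ given $M$. It increases when $Z$ is refined, and it is linear under mixtures of observations.

Upgrade the children of the root from $M$ to $M'$ one at a time, as in Lemma 8. If $Z$ denotes the data from the other children, one step lowers the entropy of the root by $\psi(\delta)-\psi(Z)$. Compare $Z$ with the two cases in which none or all of the other children are upgraded, and average over the Poisson number of children. This gives
$$d\big(\psi(\delta)-\psi(W_{t'})\big)\le h(t)-h(t')\le d\big(\psi(\delta)-\psi(W_t)\big).$$
By linearity, $(1-t)(\psi(\delta)-\psi(W_t))=\psi(\delta)-\psi(M)$, and likewise at $t'$. Directly from the definitions,
$$\mathcal J(M,\delta)-\mathcal J(M',\delta)=2\psi(\delta)-\psi(M)-\psi(M'),\qquad\psi(M')-\psi(M)=\mathcal J(M,M').$$
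Substituting into the definition of $B$, we obtain
$$(t'-t)h(t)-\tfrac d2\mathcal J(M,M')\le B(t)-B(t')\le(t'-t)h(t')+\tfrac d2\mathcal J(M,M').$$
Sum over a partition of $[0,1]$ and let its mesh tend to $0$. The error terms vanish, and the Riemann sums converge because $h$ is monotone. ∎

## 7. Appendix: Proof of Lemma 9

Let $U$ be the set of vertices at distance less than $\ell$ from vertex $1$. Let $T$ be the rooted graph formed by vertex $1$ and the edges meeting $U$. Call the vertices of $T$ outside $U$ *outer*.

Fix a possible value of $T$ that is a tree, and let $k=|U|$. Given $\sigma$, the event that this value occurs is independent of $G-U$. Its probability is always $O(n^{-|E(T)|})$, and uniformly over balanced $\sigma$ it equals
$$(1+o(1))\Big(\frac dn\Big)^{|E(T)|}e^{-dk}\prod_{uv\in T}qP(\sigma_u,\sigma_v).$$
Summing over placements, we see that the shape of $T$ converges in law to the first $\ell$ generations of the Galton–Watson tree.

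Let $\mathbb P'$ be the law under which $\sigma$ is uniform and $G-U$ is generated from $\sigma$ as usual. Conditionally on $T$, the pair $(\sigma,G-U)$ is within $o(1)$ in total variation of the law with density
$$\prod_{uv\in T}qP(\sigma_u,\sigma_v)\tag{12}$$
relative to $\mathbb P'$. Under this law the labels on $T$ follow the tree process. Given the labels outside $U$, the graph $G-U$ says nothing further about $\sigma_1$.

Revealing all labels outside $U$ can only lower the entropy of $\sigma_1$. Since $\sigma_1$ takes $q$ values, its conditional entropy is uniformly continuous in total variation. The first assertion follows.

For the second assertion, use extra randomness to extract from the $t$-sample two independent $t/2$-samples $Y'$ and $Y''$ of the vertices outside $U$. Run the algorithm of Proposition 5 on $Y'$ and on $G$ with the edges of $T$ deleted. We precede the algorithm by a uniform relabeling of the vertices, so that it treats them symmetrically.

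Let $z_u=(\mathbf 1\{u\in S_i\})_{i\le q}$, and let $\alpha$ be the empirical distribution of the pairs $(\sigma_u,z_u)$. The sample $Y''$ provides an estimate $\hat\alpha$ with $\hat\alpha-\alpha\to0$ in probability.

We claim that the law of $\alpha$ under $\mathbb P'$ is within $o(1)$ in total variation of its law when the algorithm is run on an ordinary graph $G$ and an ordinary $t/2$-sample. In the ordinary experiment, let $\mathcal U$ be the set of isolated, unrevealed vertices. Conditioning on $U\subseteq\mathcal U$ produces our experiment up to $o(1)$, because the probability of this event is asymptotically constant over balanced $\sigma$. For a statistic invariant under vertex permutations, this conditioning amounts to reweighting by $\binom{|\mathcal U|}{k}/\mathbb E\binom{|\mathcal U|}{k}$. The weight tends to $1$ in $L^1$, since $|\mathcal U|/n\to(1-t/2)e^{-d}$ in probability. This proves the claim.

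Pass to a subsequence that realizes the limit superior of $h_n(t)$ and along which the law of $\alpha$ converges. By the claim, the limit does not depend on $T$. By Proposition 5, it is supported on distributions with uniform first marginal in which $z$ is an accurate observation of the label.

Under $\mathbb P'$, the pairs $(\sigma_u,z_u)$ with $u\notin U$ are exchangeable, and they are independent of the labels and the sample in $U$. Given $\alpha$, the pairs at the outer vertices are therefore asymptotically independent draws from $\alpha$.

Now reweight by (12) and average over $T$. Consider $\sigma_1$, the shape of $T$, the sample in $U$, the outer values $z_u$ and $\hat\alpha$. Their joint law converges to that of the following experiment: draw $\alpha$ from its limit law, announce it, and show $X_{t,\ell}$, where $X$ is the observation with law $\alpha$.

All these variables except $\sigma_1$ can be computed from $G$, the $t$-sample and independent randomness. Conditional entropy is the infimum of the expected logarithmic loss over continuous, strictly positive predictors, so it is upper semicontinuous under convergence in law. Hence $\limsup h_n(t)$ is at most an average of $H(\xi\mid X_{t,\ell})$ over accurate $X$. ∎
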